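# Velocity distribution of a hard-sphere gas under steady heat conduction beyond all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kim and Hayakawa obtained the velocity distribution of a heat-conducting hard-sphere gas to second order in the heat flux. We construct an exact nonnegative solution of the nonlinear Boltzmann equation, in a half-space with a diffusely reflecting wall, whose asymptotic expansion begins with their solution. We then determine the leading exponential order of this distribution at all velocities. The local Maxwellian exponent is correct only up to a sharp threshold energy. At high speed, $\log F\sim-\frac32(|v|/V)^{2/3}$ at every point and in every direction, where $V\simeq0.235|q|/P$ is fixed by the heat flux $q$ and the normal pressure $P$. We also prove that the tail of any steady family approaching a local Maxwellian at rest is governed by a Fermat principle.

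## I. Introduction

Steady heat conduction in a dilute gas is a basic test of nonequilibrium statistical mechanics. Its velocity distribution is classical at first order in the temperature gradient [1]. Kim and Hayakawa [2] calculated it explicitly at second (Burnett) order and applied it to chemical reaction rates [3]. Hayakawa, Nishino and Kim [4] discussed the stability of this solution and found that it cannot be used naively next to a wall.

Beyond second order, the moments of the normal solution are known exactly for Maxwell molecules [5], and the whole distribution is known for the BGK model [6]. For hard spheres, low-order moments have been studied by simulation [7]. On the rigorous side there are existence theorems in a slab [8], and constructions and hydrodynamic limits for small temperature variations [9–11]. These results control the distribution in norms that do not determine its exponentially small tail. The general pointwise bounds [12–14] are Gaussian and do not identify the exponent.

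The tail matters for every activated process, and a finite order of the expansion cannot describe it. Each order is the local Maxwellian times a polynomially bounded factor, whereas a very fast molecule may have come from a distant, hotter region. This mechanism is known for electrons in a plasma [15] and is contained in the integral formula of Ref. [6]. A similar balance between a Gaussian cost and a survival probability produces the exponent $2/3$ in linear velocity-jump processes [16]. To our knowledge, the tail has not been determined for heat conduction with the true nonlinear collision operator.

We have three aims: (i) to construct an exact solution with the Kim–Hayakawa expansion, including the wall, (ii) to find its exponential order at all velocities, with exact constants, and (iii) to extend the tail law to general temperature fields.

Section II states the results. Section III constructs the solution. Sections IV and V prove matching upper and lower bounds.

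## II. The outline of the solution and its tail

We take the molecular mass and the total cross section $\pi\sigma^2$ as units and write $E=|v|^2/2$. The steady Boltzmann equation is

$$v\cdot\nabla F=Q(F,F),\qquad Q(f,h)=Q_+(f,h)-\tfrac12\big(f\nu[h]+h\nu[f]\big),\tag{1}$$

where

$$\nu[f]=\int|v-v_*|f(v_*)\,dv_*,\qquad Q_+(f,h)=\int\!\!\int_{S^2}|v-v_*|f(v')h(v_*')\,\frac{de}{4\pi}\,dv_*,$$

and $v',v_*'=\frac12(v+v_*\pm|v-v_*|e)$. A solution satisfies (1) in integrated form along lines parallel to $v$, for all $v$ outside a fixed null set. Pointwise statements refer to these $v$. We use

$$M(c)=(2\pi)^{-3/2}e^{-|c|^2/2},\qquad \langle c\rangle=\max(1,|c|),\qquad w_s(c)=\langle c\rangle^{-s}.$$

In a planar state $F(x,v)$ without mass flux, $P=\int v_1^2F\,dv$ and $q=\int v_1EF\,dv$ are constant. Let $q<0$. The heat conductivity is $\kappa_0\sqrt T$, where $\kappa_0=75\sqrt\pi\,b_{11}/64$ and $b_{11}\simeq1.025$ [2,4]. We measure velocities in units of

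$$V=\frac{|q|}{2\kappa_0P}\simeq0.235\,\frac{|q|}{P}.\tag{2}$$

The two scaling symmetries of (1) then let us take $P=1$ and $q=-2\kappa_0$.

The Chapman–Enskog solution depends on $x$ through $t=\sqrt T$:

$$F\sim\sum_{k\ge0}F_k(t,v),\qquad \frac{dt}{dx}\sim\sum_{k\ge1}g_k(t),\qquad F_0=t^{-5}M(v/t).$$

For $k\ge1$ its terms are axisymmetric about the $v_1$ axis and satisfy

$$g_kv_1\partial_tF_0-2Q(F_0,F_k)=\sum_{j=1}^{k-1}\big[Q(F_j,F_{k-j})-g_jv_1\partial_tF_{k-j}\big],\tag{3}$$

$$\int\big(v_1,\ v_1^2,\ v_1E,\ |v|^2-3t^2\big)F_k\,dv=(0,0,-2\kappa_0\delta_{k1},0).\tag{4}$$

These equations have a unique solution (Section III). By scaling,

$$F_k=t^{-5-k}f_k(v/t),\qquad g_k(t)=g_k(1)t^{-1-k},\qquad g_1=t^{-2}.$$

Thus $1/t$ is the local Knudsen number up to a constant factor. Since the density is $t^{-2}$ at leading order, $t$ also measures optical depth. The cases $k=1,2$ are the equations solved in Ref. [2]. We normalize by $P$ instead of $nT$, which changes $f_2$ by a multiple of $M$.

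**Theorem 1.** *There are $T_*,\lambda>0$ with the following property. For every $T_w\ge T_*$, equation (1) has a nonnegative planar solution on $x\ge0$, with diffuse reflection at temperature $T_w$, zero mass flux, $P=1$ and $q=-2\kappa_0$. There is a coordinate $t(x)$ with*

$$t_0:=t(0)=\sqrt{T_w}+O(1),\qquad dt/dx=t^{-2}\big(1+O(1/t)\big),$$

*such that for every $N\ge1$*

$$\Big|t^5F(x,tc)-\sum_{k<N}t^{-k}f_k(c)\Big|\le C_N\big(t^{-N}+t_0^{-1}e^{-\lambda(t-t_0)}\big)w_{20}(c).\tag{5}$$

The condition $T_w\ge T_*$ says that the Knudsen number at the wall is small. The temperature ratio is infinite, since $T\sim(3x)^{2/3}$ as $x\to\infty$. The exponential term in (5) bounds the Knudsen layer.

To describe large velocities, define

$$I(t,E)=\min_{t'\ge t}\Big[\frac{E}{t'^2}+t'-t\Big]=
\begin{cases}E/t^2,&|v|^2\le t^3,\\[2pt] \frac32|v|^{2/3}-t,&|v|^2\ge t^3.\end{cases}\tag{6}$$

In the bracket, $E/t'^2$ is the cost of producing the molecule at depth $t'$, and $t'-t$ is the cost of its flight to $t$.

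**Theorem 2.** *For every $\eta\in(0,\frac12]$ there is $C_\eta$, independent of $T_w$, such that the solution of Theorem 1 satisfies*

$$C_\eta^{-1}e^{-(1+\eta)I(t,E)}\le t^5F(x,v)\le C_\eta e^{-(1-\eta)I(t,E)}\tag{7}$$

*for $t\ge t_0+2$ and all $v$. The upper bound holds up to the wall. At every $x>0$, uniformly in direction and with $V$ restored,*

$$\lim_{|v|\to\infty}\frac{\log F(x,v)}{(|v|/V)^{2/3}}=-\frac32.\tag{8}$$

The Maxwellian exponent therefore ends at $E/T=t/2$. Although the fast molecules come from the hot side, the limit (8) is isotropic. No Gaussian moment of $F$ is finite.

Equation (8) also changes the Arrhenius law at high activation energy. Let $\mathcal R(E_a)$ be the integral of $|v-v_*|F(v)F(v_*)$ over $|v-v_*|^2\ge4E_a$. This is proportional to the rate of collisions with relative energy above $E_a$. At fixed $x>0$, with the mass $m$ restored,

$$\log\mathcal R(E_a)\sim-\frac32\Big(\frac{4E_a}{mV^2}\Big)^{1/3}\qquad(E_a\to\infty).\tag{9}$$

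The upper bound follows from (8) and $|v|^{2/3}+|v_*|^{2/3}\ge|v-v_*|^{2/3}$. The lower bound follows by restricting $v_*$ to a fixed ball.

Formula (6) is an instance of a general principle. Let $\Omega\subset\mathbb R^3$ be a bounded convex $C^1$ domain, or a slab with planar fields. Let $n_0,T\in C^1(\overline\Omega)$ be positive. The optical distance $d(x,y)$ is the infimum of $\int n_0|dx|$ over polygonal paths in $\Omega$ from $y$ to $x$.

**Theorem 3.** *Let $F^\varepsilon$ solve $\varepsilon v\cdot\nabla F^\varepsilon=Q(F^\varepsilon,F^\varepsilon)$ with diffuse reflection at temperature $T|_{\partial\Omega}$. Assume that*

$$\sup_{x,v}\langle v\rangle^{20}\big|F^\varepsilon-n_0T^{-3/2}M(v/\sqrt T)\big|\to0\qquad(\varepsilon\to0).$$

*Then $F^\varepsilon\ge0$ for small $\varepsilon$, and locally uniformly in $(x,\xi)\in\Omega\times\mathbb R^3$,*

$$-\varepsilon\log F^\varepsilon(x,\xi/\sqrt\varepsilon)\to J(x,|\xi|):=\inf_{y\in\Omega}\Big[\frac{|\xi|^2}{2T(y)}+d(x,y)\Big].\tag{10}$$

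The variation of $T$ need not be small. The paths in (10) may be curved, because deflections cost nothing at this exponential order.

The proofs use two classical formulas of Carleman [17]. The first is

$$Q_+(f,h)(v)=\frac1\pi\int\frac{f(v')}{|v'-v|}\Big(\int_{\Pi}h\Big)dv',\tag{11}$$

where $\Pi$ is the plane through $v$ normal to $v'-v$. The second holds for radial functions:

$$Q_+(f,h)(v)=\frac{8\pi}{|v|}\iint_{r^2+\rho^2\ge|v|^2}f(r)h(\rho)\min\!\Big(r,\rho,|v|,\sqrt{r^2+\rho^2-|v|^2}\Big)r\rho\,dr\,d\rho.\tag{12}$$

Let $s\ge20$, and let $f,h$ be radial with $0\le f\le Aw_s$ and $0\le h\le Bw_s$. Then $Q_+(f,h)\le CAB$, and for $|v|\ge2$,

$$|v|^{s-1}Q_+(f,h)\le\frac{2}{s-2}\big(A\|h\|_1+B\|f\|_1\big)+\frac{C_sAB}{|v|^2}.\tag{13}$$

Estimates of this type go back to Carleman; see also Ref. [18]. To prove (13), consider first the region $\rho\le|v|/2$ in (12). Bound the minimum by $\rho$ and use

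$$\int_{\sqrt{|v|^2-\rho^2}}^\infty r^{1-s}dr\le\frac{|v|^{2-s}}{s-2}\Big(1+\frac{C_s\rho^2}{|v|^2}\Big).$$

The region $r\le|v|/2$ is symmetric. The rest contributes at most $C_sAB|v|^{4-2s}$ to $Q_+$. The proof also shows that, in the leading term of (13), $A$ and $B$ need only bound $f/w_s$ and $h/w_s$ at speeds above $|v|/2$.

## III. Existence of the solution

All functions in this section are axisymmetric. Let $X$ and $X_G$ have the norms $\sup\langle v\rangle^{20}|h|$ and $\sup\langle v\rangle^3e^{|v|^2/4}|h|$. Put $X'=\langle v\rangle X$ and $X_G'=\langle v\rangle X_G$. Let $X_{G,0}'\subset X_G'$ be the subspace annihilated by the invariants $(\varphi_0,\varphi_1,\varphi_2)=(1,v_1,|v|^2)$.

By (13), $Q:X\times X\to X'$ is bounded. Grad's theory [19] gives the same for $X_G$ and $X_G'$. It also shows that $L=-2Q(M,\cdot)$ maps $X_G$ onto $X_{G,0}'$, with kernel spanned by the $\varphi_iM$.

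### A. Summation of the expansion

The left sides of (3) and (4) define a linear map of $(F_k,g_k)$ from $X_G\times\mathbb C$ to $X_{G,0}'\times\mathbb C^4$. It is holomorphic in $t$ near $1$.

At $t=1$ this map is invertible. Equation (3) determines $F_k$ up to $g_k$ and three kernel coefficients. The moment $\int v_1(E-\frac52)F_k\,dv$ does not involve the kernel coefficients and contains $g_k$ with coefficient $-2\kappa_0\ne0$. It therefore fixes $g_k$, and the other three conditions fix the kernel coefficients.

The inverse is thus bounded and holomorphic on a disc $|t-1|<r<1$. The right side of (3) lies in $X_{G,0}'$, because the fluxes in (4) do not depend on $t$. This solves the recursion uniquely.

Define $N_k(h)=\sup(r-|t-1|)^k\|h(t)\|$. Cauchy's estimate gives $N_{k+1}(\partial_th)\le e(k+1)N_k(h)$. Hence $A_k=N_{k-1}(F_k)+N_{k-1}(g_k)$ satisfies

$$A_k\le Ck\sum_{j=1}^{k-1}A_jA_{k-j}\qquad(k\ge2).$$

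Since $k\sum_j(j-1)!(k-j-1)!\le6(k-1)!$, induction gives $A_k\le(6C)^{k-1}A_1^k(k-1)!$. For some $B\ge1$, therefore,

$$\|f_k\|_{X_G}+\|\partial_tF_k(1)\|_{X_G}+|g_k(1)|\le B^kk!\qquad(k\ge1).$$

Take a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set

$$F^a=F_0+\sum_{k\ge1}\chi\Big(\frac t{4Bk}\Big)F_k,\qquad g=\sum_{k\ge1}\chi\Big(\frac t{4Bk}\Big)g_k.$$

On the support of the $k$th cutoff we have $B^kk!\,t^{-k}\le4^{-k}$. It follows that $F^a$ has the asymptotic expansion in (5), that $g=t^{-2}(1+O(1/t))$, and that $g'/g=O(1/t)$.

Introduce the norms at velocity scale $t$,

$$\|h\|_t=\|t^5h(t\,\cdot)\|_X,\qquad \|S\|_t'=\|t^4S(t\,\cdot)\|_{X'}.$$

In $gv_1\partial_tF^a-Q(F^a,F^a)$, all terms of total order at most $t/(8B)$ cancel by (3). A remaining product of orders $i$ and $j$ has norm at most $Ct^{-2}4^{-i-j}$. Consequently

$$\mathcal E:=v_1\partial_tF^a-g^{-1}Q(F^a,F^a)\quad\text{satisfies}\quad\|\mathcal E\|_t'\le Ce^{-t/(8B)}.\tag{14}$$

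### B. The linear Knudsen layer

Consider, for unknowns $h$ and $a,b\in\mathbb R$,

$$v_1\partial_yh+Lh=S\quad(y>0),\qquad h(0,v)=r(v)+(a+b|v|^2)M\quad(v_1>0).\tag{15}$$

We use the known solution of the hard-sphere Milne problem with zero mass flux [20–22]. For every $\alpha'>0$ there are $\alpha\in(0,\alpha')$ and $C$ with the following property. If $r\in X_G$ and $S$ are continuous, and $e^{\alpha'y}S$ is bounded in $X_{G,0}'$, then (15) has a unique solution $(h,a,b)$ with $h$ decaying exponentially in $X_G$. It satisfies

$$|a|+|b|+\sup_ye^{\alpha y}\|h\|_{X_G}\le C\Big(\|r\|_{X_G}+\sup_ye^{\alpha'y}\|S\|_{X_G'}\Big).\tag{16}$$

For $\alpha'\le\frac14$, existence and the bound (16) extend to $X$ and $X'$, without continuity or orthogonality assumptions on the data. To see this we use Caflisch's splitting [23].

Write $L=\nu-K$, where $\nu=\nu[M]\ge|v|$. By (13) and the remark after it, $|Kh|\le\frac13\nu w_{20}\|h\|_X$ outside a large ball. Let $\chi_0(v)$ be a smooth radial cutoff equal to $1$ on that ball. Integration along characteristics solves

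$$v_1\partial_yh_1+\nu h_1=S+(1-\chi_0)Kh_1,\qquad h_1(0)=r\quad(v_1>0)$$

in the norm $\sup e^{\alpha'y}\|h_1\|_X$, with contraction factor at most $\frac43\cdot\frac13$.

The remaining source $S_1=\chi_0Kh_1$ is continuous and compactly supported in $v$. Choose $\psi_j\in C_c^\infty$ with $\int v_1\varphi_i\psi_j\,dv=\delta_{ij}$, and put

$$h_2=-\sum_j\psi_j\int_y^\infty\!\!\int\varphi_jS_1\,dv\,dy'.$$

The cited theorem applies to the source $S_1-(v_1\partial_y+L)h_2$ and the boundary datum $-h_2(0)$. Adding its solution to $h_1+h_2$ proves the extension. The resulting linear solution operator does not depend on $\alpha'$.

Fix $\lambda\le1/(16B)$ such that $2\lambda$ is at most the rate $\alpha$ belonging to $\alpha'=\frac14$.

### C. The nonlinear problem

Put $\bar t=\sqrt{T_w}$, $t_0=\bar t+\zeta$ and $t=t_0+y$, where $|\zeta|\le\zeta_0$. The constant $\zeta_0$ will be fixed below, and $\bar t$ is large in terms of it. Define $x$ by $dt/dx=g(t)$ and $x(t_0)=0$.

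We seek $F=F^a+h$ with incoming value $W=F_0(t_0,v)\exp(a+b|v|^2/\bar t^2)$. Define

$$\mathcal L(h,a,b)=\Big(v_1\partial_yh-\frac2gQ(F^a,h),\ \ h(0)-\big(a+b|v|^2/\bar t^2\big)F_0(\bar t)\Big),$$

with the second component restricted to $v_1>0$. The problem becomes

$$\mathcal L(h,a,b)=\Big(\frac1gQ(h,h)-\mathcal E,\ \ W-F^a(t_0)-\big(a+b|v|^2/\bar t^2\big)F_0(\bar t)\Big).\tag{17}$$

We measure unknowns by $|a|+|b|+\sup e^{\lambda y}\|h\|_{\bar t+y}$, and data $(S,r)$ by $\|r\|_{\bar t}+\sup e^{\lambda y}\|S\|'_{\bar t+y}$.

To build an approximate right inverse of $\mathcal L$, take data of norm one and a large integer $p$. For each integer $j\ge0$, solve (15) on $y\ge y_j=\max(0,j-p)$ with source $1_{[j,j+1)}S$. Use the velocity scale $\bar t$ if $j\le p$, and $\bar t+j$ otherwise. Use the boundary datum $r$ for $j=0$, and zero otherwise. Call the solution $(h_j,a_j,b_j)$. The extended bound (16), with $\alpha'=\lambda/2$ and with $\alpha'=\frac14$, gives at that velocity scale

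$$\|h_j(y)\|\le Ce^{-\lambda j}\min\big\{e^{\lambda p/2},\ e^{p/4-2\lambda(y-y_j)}\big\}.\tag{18}$$

Let $\chi_j(y)$ cut $h_j$ off on the right across $[j+p^2,j+p^2+1]$. If $j>p$, let it also cut off on the left across $[j-p,j-p+1]$. Define

$$G(S,r)=\Big(\sum_j\chi_jh_j,\ \sum_{j\le p}a_j,\ \sum_{j\le p}b_j\Big).$$

Then $\|G\|\le C_p$, the operator $G$ does not depend on $\zeta$, and the boundary datum is reproduced exactly.

There are two errors in $\mathcal LG$. The first is $\sum_jv_1\chi_j'h_j$, which has boundedly many terms at each $y$ and is controlled by (18). The second comes from freezing the coefficients, which vary by $O((p^2+\zeta_0)/\bar t)$ on the support of each $\chi_j$. Thus

$$\|\mathcal LG-\mathrm{Id}\|\le Ce^{-\lambda p/2}+Ce^{p/4-\lambda p^2}+C_p(1+\zeta_0)/\bar t\le\tfrac12,$$

if we first fix $p$ and then take $\bar t$ large.

At $(h,a,b)=0$ the right side of (17) has norm at most $C/\bar t$, by (14). On a ball of radius $O(1/\bar t)$, its Lipschitz constant is $O((1+\zeta_0)/\bar t)$. Substituting $(h,a,b)=G(S,r)$ therefore turns (17) into a contraction. Its solution is continuous in $\zeta$ and has norm at most $C_1/\bar t$, with $C_1$ independent of $\zeta_0$.

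The Maxwellian $W$ has temperature $T_w$ exactly when

$$b=\tfrac12(\bar t^2/t_0^2-1)=-\zeta/\bar t+O(\zeta_0^2/\bar t^2).$$

With $\zeta_0=C_1+1$, the intermediate value theorem provides such a $\zeta$.

The fluxes of $F$ are constant, and those of $h$ vanish at infinity. Hence they equal $(0,1,-2\kappa_0)$. Zero mass flux means that $W$ is precisely the diffusely reflected distribution. This proves Theorem 1 apart from nonnegativity, which is shown next.

## IV. Upper bound of the distribution

We treat Theorems 2 and 3 together. Given positive reference fields $n(x)$ and $\theta(x)$, write

$$c=v/\theta,\qquad F=n\theta^{-3}f(x,c).$$

In both settings there is a function $\delta(x)\le\delta_0$, with $\delta_0$ a small absolute constant, such that

$$|\nabla\log n|+|\nabla\log\theta|\le\delta n,\qquad |f-M|\le\delta w_{20},\tag{19}$$

and $0\le f\le e^{-(1-\delta)|c|^2/2}$ on the incoming boundary.

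- In the half-space, take $n=g(t)$, $\theta=t$ and $\delta=C_0/t$.
- For Theorem 3, take $F=F^\varepsilon/\varepsilon$, $n=n_0/\varepsilon$ and $\theta=\sqrt T$. Here $\delta$ is a constant that tends to zero with $\varepsilon$.

From (19) we obtain

$$\big|\nu[f]-|c|\big|\le C\delta|c|+C.\tag{20}$$

Let $d\ell=n|dx|$ be optical length along a characteristic. Consider $Z=\mu(x)\langle c\rangle^se^{\Psi(x,v)}f$, and put $\omega=\mu\theta^{3-s}/n$. For $|c|>1$ we have $Z=\omega|v|^se^\Psi F$, so that

$$\frac{dZ}{d\ell}+DZ=\mu|c|^{s-1}e^\Psi Q_+(f,f),\qquad D\ge1-C\delta-\frac C{|c|}-\frac{|\nabla\log\omega|+|\nabla_x\Psi|}{n}.\tag{21}$$

We use the following maximum principle. Suppose that $Z\ge0$ is bounded and that $Z\le z$ for $|c|\le R$ and on the incoming boundary. If $dZ/d\ell+D_0Z\le D_0z$ for $|c|>R$, with $D_0>0$, then $Z\le z$ everywhere. Indeed, $(Z-z)e^{D_0\ell}$ is nonincreasing there. A backward characteristic either reaches $|c|\le R$, reaches the boundary, or has infinite optical length.

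For given $s$ and $\eta$ we can choose $\mu$, bounded above and below by positive constants depending only on $s$ and $\eta$, such that

$$|\nabla\log\omega|\le\eta n/4.\tag{22}$$

For Theorem 3, $\mu=1$ works when $\varepsilon$ is small. In the half-space, take $\mu=1$ for $t\ge Cs/\eta$, and continue $\omega$ as a constant to smaller $t$.

### A. Nonnegativity and polynomial decay

Take $s=20$, $\mu=1$ and $\Psi=0$, and let $Z=\langle c\rangle^{20}f_-$ have supremum $\bar Z$. It obeys (21) as an inequality, with $Q_+(f,f)$ replaced by $2Q_+(f_+,f_-)$.

Choose $R$ large, and then $\delta_0$ so small that $f_-=0$ for $|c|\le R$ and $\|M+\delta_0w_{20}\|_1\le1.1$. Apply (13) to the radial majorants $M+\delta_0w_{20}$ and $\bar Zw_{20}1_{|c|>R}$. For $|c|>R$ the right side of (21) is at most

$$\big(4.4/18+CR^{-2}\big)\bar Z\le\bar Z/3,$$

while $D\ge\frac34$. Hence $\bar Z\le\frac49\bar Z$. Thus $F\ge0$, and Theorem 1 is proved.

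Next we show that

$$f\le C_sw_s\quad\text{for every integer }s\ge20.\tag{23}$$

In Theorem 3 this holds once $\varepsilon$ is small in terms of $s$.

Assume (23) for one $s$. Take $e^\Psi=\min(\langle c\rangle,\Gamma)$ with $\Gamma\ge1$, and choose $\mu$ by (22) with $\eta=\frac12$. Then $\bar Z=\sup Z$ is finite. Since $|c|\le|c'|+|c_*'|$,

$$e^\Psi Q_+(f,f)\le2Q_+(f,e^\Psi f).$$

The two arguments on the right have the radial majorants

$$\bar f=\min(M+\delta_0w_{20},\,C_sw_s),\qquad \min(\bar Z\mu^{-1}w_s,\,Cw_{19}).$$

For $|c|$ above a large $R$, (13) bounds the right side of (21) by $\bar Z/3+C'$, and $D\ge\frac34$. Here $R$ and $C'$ are independent of $\Gamma$. So are the bounds on $Z$ for $|c|\le R$ and on the incoming boundary. It follows that $\bar Z\le\frac49\bar Z+C''$. Letting $\Gamma\to\infty$ gives (23) for $s+1$.

### B. The sharp exponential bound

**Lemma 1.** *For each $\eta\in(0,\frac12]$ there are $R$, $\delta_1$ and $C_\eta$ with the following property. (In Theorem 3, $\varepsilon$ is small in terms of $\eta$.) Suppose that $\Phi(x,E)\ge0$ is locally Lipschitz in $x$, and:*

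1. *$\Phi$ is concave and nondecreasing in $E$;*
2. *$\Phi\le(1-\eta)|c|^2/2$ and $|\nabla_x\Phi|\le(1-\eta)n$;*
3. *$\Phi\le|c|^2/R^2$ and $\nabla_x\Phi=0$ wherever $\delta(x)>\delta_1$.*

*Then $f\le C_\eta e^{-\Phi}$.*

*Proof.* Put $\Psi=\min(\Phi,\Gamma)$ with $\Gamma\ge0$, and $H=e^\Psi f$. A nonnegative concave function is subadditive, and $E\le E'+E_*'$ in a collision. Therefore

$$e^\Psi Q_+(f,f)\le Q_+(H,H).$$

We shall take $R\ge3$, and then $\delta_1\le\eta/2$ so small that $\delta_1w_{20}\le M$ for $|c|\le R$. Conditions 2 and 3 then give, for $|c|\le R$ and on the incoming boundary,

$$H\le h_0:=e\bar f+e^{-\eta|c|^2/4}.$$

The important point is that $\|h_0\|_1\le N_\eta$ with $N_\eta$ independent of $s$, $R$ and $\Gamma$.

Choose $s\ge20$ with $4(N_\eta+1)/(s-2)\le\eta/8$, and choose $\mu$ by (22). Set $B_1=\sup\mu\langle c\rangle^sh_0$. This constant is independent of $R$ and $\Gamma$.

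Let $\bar Z(\Gamma)=\sup\mu\langle c\rangle^sH$, which is finite by (23), and suppose that $\bar Z(\Gamma)\le2B_1$. Then $H$ has the radial majorant

$$h_01_{|c|\le R}+2B_1\mu^{-1}w_s1_{|c|>R}.$$

This is at most $2B_1\mu^{-1}w_s$, and its integral is at most $N_\eta+1$ for large $R$. By (13), increasing $R$ if necessary,

$$\mu|c|^{s-1}Q_+(H,H)\le2B_1\big(\eta/8+C_\eta R^{-2}\big)\le\eta B_1/2\qquad(|c|>R).$$

We also have $D\ge\eta/2$ for $|c|>R$, if $R$ is large and $\delta_1$ is small. Where $\delta\le\delta_1$, this follows from condition 2 and (22). Elsewhere it follows from $\nabla_x\Psi=0$. The maximum principle now gives $\bar Z(\Gamma)\le B_1$.

Finally, $\bar Z(0)\le B_1$, and $\bar Z$ is continuous because $\bar Z(\Gamma)\le\bar Z(\Gamma+\tau)\le e^\tau\bar Z(\Gamma)$. It cannot enter $(B_1,2B_1]$, so it never exceeds $B_1$. Let $\Gamma\to\infty$. ∎

In the half-space, apply the lemma to

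$$\Phi=(1-\eta)\,I\big(\max(t,t_2),E\big),\qquad t_2=RC_0/\delta_1.$$

By (6), $I$ is concave and increasing in $E$, with $I\le E/t^2$ and $-1\le\partial_tI\le0$. Where $\delta>\delta_1$ we have $t<t_2/R$. All three conditions follow. Since $\Phi\ge(1-\eta)I(t,E)-t_2$, we obtain the upper bound in (7).

For Theorem 3, take

$$\Phi=(1-\eta)\inf_y\big[E/T(y)+d(x,y)/\varepsilon\big].$$

This is an infimum of increasing affine functions of $E$, which gives condition 1. Condition 2 follows from the choice $y=x$ and the triangle inequality. Condition 3 is empty for small $\varepsilon$. Hence

$$F^\varepsilon(x,\xi/\sqrt\varepsilon)\le C_\eta e^{-(1-\eta)J(x,|\xi|)/\varepsilon}.\tag{24}$$

## V. Lower bound of the distribution

The lower bound combines three processes: free flight, local production of a fast molecule, and deflection. Dropping the gain term and using (20) gives the flight estimate

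$$F(x,v)\ge F(y,v)\exp\Big[-\int_y^x\big(1+C\delta+C/|c|\big)d\ell\Big]\tag{25}$$

whenever $x-y$ points along $v$.

Let $\mathcal B(x,\rho)$ be the ball of Euclidean radius $\rho/n(x)$ about $x$, with $\rho\le1$. In the next two proofs we rescale so that $n(x)=\theta(x)=1$. Then (19) gives $|F-M|\le C(\sup\delta)w_{20}$ and $\nu[F]\le C\langle v\rangle$ on the ball. Integrating (1) backward for a time $\rho'/\langle v\rangle$ inside the ball gives

$$F(y,v)\ge\frac{\rho'}{C\langle v\rangle}\inf_{|y'-y|\le\rho'}Q_+(F,F)(y',v).\tag{26}$$

### A. Production and deflection

The next proof adapts the energy-doubling iteration of Refs. [13,14]. Starting the iteration at a large energy makes its exponent sharp.

**Lemma 2.** *If $\mathcal B(x,1)\subset\Omega$ and $\delta$ is small enough on this ball in terms of $\eta>0$, then*

$$f(x,c)\ge C^{-1}e^{-(1+\eta)|c|^2/2}\qquad\text{for all }c.$$

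*Proof.* Put $E_k=4+2^k(E_0-4)$, where $E_0>5$. Let $\beta_k$ be the infimum of $F$ over $\mathcal B(x,2^{-k})\times\{E\le E_k\}$.

For $E\le E_{k+1}$, apply (12) to the radial minorant $\beta_k1_{E\le E_k}$, keeping only incoming energies in $[E/2+1,E/2+2]$. This gives $Q_+(F,F)\ge8\pi\beta_k^2/\langle v\rangle$. By (26),

$$\beta_{k+1}\ge\frac{\beta_k^2}{C4^kE_0},\qquad\text{so}\qquad-\log\beta_k\le2^k\big(-\log\beta_0+\log E_0+C\big).$$

Fix a large $\bar E$, and take $\delta$ so small that $F\ge M/2$ on the ball for $E\le2\bar E$. Every $E\ge\bar E$ equals $E_k$ for some $k$ and some $E_0\in[\bar E,2\bar E]$. Then

$$-\log F(x,v)\le E\,\frac{E_0+\log E_0+C}{E_0-4}\le(1+\eta)E,$$

provided $\bar E$ is large in terms of $\eta$. Smaller energies are covered by $F\ge M/2$. ∎

We take $\delta_0$ small enough that Lemma 2 always applies with $\eta=1$.

**Lemma 3.** *Let $0<\gamma<1$ and $\mathcal B(x,\rho)\subset\Omega$. There are $R_\gamma$ and $C_{\gamma,\rho}$ such that, for $|v|\ge R_\gamma\theta(x)$ and every unit vector $e$,*

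$$F(x,v)\ge C_{\gamma,\rho}^{-1}\inf\big\{F(y,v'):\ y\in\mathcal B(x,\rho),\ \big|v'-|v|e\big|\le\gamma|v|\big\}.$$

*Proof.* Choose $k\ge4$ with $\cos^{-k}(\pi/k)\le1+\gamma/2$. Turning through equal angles, construct $u_0=v,u_1,\dots,u_k$ with $u_{i+1}-u_i\perp u_i$ and with $u_k$ along $e$. All these speeds lie between $|v|$ and $(1+\gamma/2)|v|$.

Let $U_i$ be the velocity ball about $u_i$ of radius $r_i=10^{i-k}\gamma|v|/2$. Then $U_k$ lies in the velocity set of the statement.

Suppose that $F(y,\cdot)\ge\beta$ on $U_{i+1}$, and let $u\in U_i$ and $\hat u=u/|u|$. The plane $u+u^\perp$ passes within $4r_i=0.4r_{i+1}$ of $u_{i+1}$. It therefore contains a disc of radius $r_{i+1}/4$ lying within $0.65r_{i+1}$ of $u_{i+1}$. Consider

$$v'=u+z+\tau\hat u,\qquad u+z\text{ in this disc},\qquad|\tau|\le\frac{|z|}{2|u|}.$$

For large $|v|$ these points lie in $U_{i+1}$, and $|v'-u|\le2|z|$.

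The plane $\Pi$ in (11), taken through $u$, is at distance $|\tau||u|/|v'-u|\le\frac12$ from the origin. Since $F\ge C^{-1}$ on the unit velocity ball, (11) gives

$$Q_+(F,F)(y,u)\ge\frac{\beta r_{i+1}^2}{C|u|}\ge\frac{\beta|v|}{C_\gamma}.$$

By (26), a lower bound $\beta$ on $\mathcal B(x,(i+1)\rho/k)\times U_{i+1}$ thus yields the lower bound $\beta/C_{\gamma,\rho}$ on $\mathcal B(x,i\rho/k)\times U_i$. Iterate from $i=k-1$ down to $i=0$. ∎

### B. The tail in the half-space

Let $t\ge t_0+2$, so that $\mathcal B(x,1)\subset\Omega$. Fix a small $\gamma$ and a large $t_3$ depending on it. Put $t_*=|v|^{2/3}$. There are three cases.

If $\max(t,t_*)\le t_3$, then $|c|$ is bounded, and Lemma 2 with $\eta=1$ gives the lower bound in (7).

If $t\ge\max(t_*,t_3)$, then $I=|c|^2/2$, and Lemma 2 gives the bound directly.

Suppose finally that $t_*\ge\max(t,t_3)$. Then $|c|\ge\sqrt{t_*}\ge R_\gamma$. Apply Lemma 3 with $e=(-1,0,0)$. Trace each resulting pair $(y,v')$ backward to the level $t_*+2$. The optical length of this flight is at most $(1+C\gamma)(t_*-t+4)$. Along it,

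$$|v'|/\theta\ge\sqrt{t_*}/3,\qquad\int\delta\,d\ell\le C\log t_*.$$

Use Lemma 2 with $\eta=\gamma$ at the starting point and (25) along the flight. Since $E/t_*^2=t_*/2$,

$$-\log F(x,v)\le(1+C\gamma)\Big(\frac{t_*}2+t_*-t\Big)+C\sqrt{t_*}+C_\gamma.\tag{27}$$

The expression in the large parentheses equals $I(t,E)\ge t_*/2$, so $C\sqrt{t_*}$ can be absorbed. Taking $\gamma$ small in terms of $\eta$ proves (7).

At any fixed $x>0$, the same argument with a smaller $\rho$ gives (27) for large $|v|$, with a constant depending on $x$. Together with the upper bound this proves (8), and Theorem 2 follows.

### C. The Fermat principle

Define the upper semicontinuous function

$$U(x,r)=\limsup_{\varepsilon\to0,\ x'\to x,\ |\xi|\to r}\big[-\varepsilon\log F^\varepsilon(x',\xi/\sqrt\varepsilon)\big],$$

where the direction of $\xi$ is unrestricted. Lemma 2 gives

$$U(y,r)\le\frac{r^2}{2T(y)}.\tag{28}$$

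Let $r>0$ and let $x\ne y$ lie in $\Omega$. Apply Lemma 3 at $x'$ with $e=(x-y)/|x-y|$, and trace backward over the distance $|x-y|$. The starting point lies within $C\gamma+o(1)$ of $y$, and the rescaled speed lies within $C\gamma+o(1)$ of $r$. The constant in Lemma 3 disappears on taking $\varepsilon\log$. By (25),

$$U(x,r)\le\sup_{|y'-y|+|r'-r|\le C\gamma}U(y',r')+\int_{[y,x]}n_0|dx|+C\gamma.$$

Let $\gamma\to0$ and use upper semicontinuity. Iterating along polygonal paths gives $U(x,r)\le U(y,r)+d(x,y)$. With (28), which also covers $r=0$, we obtain $U\le J$.

Since $J$ is continuous, the definition of $U$ makes this bound uniform on compact sets. The opposite bound is (24). Theorem 3 is proved.

## VI. Conclusion

The second-order distribution of Kim and Hayakawa is the beginning of the asymptotic expansion of an exact nonnegative solution with a physical wall. For that solution, the local Maxwellian gives the correct exponent up to $E/T=t/2$. Above this threshold the distribution is supplied by hotter regions, and its tail is $\exp[-(\frac32+o(1))(|v|/V)^{2/3}]$. More generally, the tail of a steady state near local equilibrium at rest is obtained by minimizing a Boltzmann exponent plus an optical distance.

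Theorems 1 and 2 require only a small Knudsen number at the wall, whereas Theorem 3 assumes convergence to the local Maxwellian. We have not determined the subleading dependence of the tail on direction, and we have not treated dynamical stability.
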